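\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\HH{{\mathbb H}}
\def\Ex{{\mathbb E}}
\def\E{{\mathcal E}}
\def\He{{\mathcal H}}
\def\K{{\mathcal K}}
\def\MA{\operatorname{MA}}
\def\tr{\operatorname{tr}}
\def\ii{{\mathbf i}}
\def\jj{{\mathbf j}}
\def\kk{{\mathbf k}}

\begin{document}
\title[Broadcast channels with constant gains]{On broadcast channels with constant gains known to finite precision}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a multiple antenna Gaussian broadcast channel has at most one degree of freedom when the transmitter knows the gains only to finite precision, even if the gains never change. This settles the collapse conjecture for compound channels with a continuum of states, and for block fading with any coherence time. For the basic two user model we determine the sum capacity up to $o(1)$ at high power. The main tool is a Kakeya estimate that is uniform in the dimension and has the sharp leading constant.
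\end{abstract}
\maketitle

\section{Broadcast channels and Kakeya estimates}

A transmitter with $M$ antennas sends independent, uniformly distributed messages $W_1,\ldots,W_K$ to $K$ receivers. A code of length $n$ and power $P$ maps the messages to vectors $x_1,\ldots,x_M\in\R^n$ with $\Ex|x_m|^2\le nP$. The $n$ time slots are cut into blocks of length $T$, the last one possibly shorter. On each block, receiver $k$ observes
$$Y_k=g_k\cdot x+Z_k,\qquad g_k\cdot x:=\sum_{m=1}^Mg_{k,m}x_m,$$
where $Z_k$ is standard Gaussian noise. The gain $g_k\in\R^M$ is drawn independently on each block from a law $\mu_k$. The receiver knows its gains, while the transmitter knows only the laws. We allow the coherence time $T$ to be infinite, in which case the gains are constant.

We say that the gains are known to {\em finite precision} if, for some constant $D$, all $\mu_k$ are supported in the ball of radius $D$, and $\mu_2,\ldots,\mu_K$ have densities bounded by $D$. The law $\mu_1$ may be a point mass.

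Suppose $W_k$ takes about $e^{nR_k}$ values. The sum capacity $C_T(P)$ is the supremum of $R_1+\ldots+R_K$ over the rates for which the error probabilities can be made to tend to zero as $n\to\infty$. Serving one receiver gives about $\frac12\log P$. Generic gains that are known exactly allow $\min(M,K)$ times as much. This factor is the number of degrees of freedom.

\begin{conjecture}[Collapse of the degrees of freedom]
\label{conj}
If the gains are known to finite precision, then $C_T(P)\le(\frac12+o(1))\log P$ as $P\to\infty$.
\end{conjecture}

The collapse was predicted by Lapidoth, Shamai and Wigger \cite{LSW} for gains that receive fresh randomness in every slot. Davoodi and Jafar \cite{DJ} proved it in that setting, which includes $T=1$. Their argument needs the gains in different slots to have a bounded joint density, and this fails as soon as $T\ge2$. In other networks the answer is known to depend on the coherence time \cite{DJ2}.

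Weingarten, Shamai and Kramer \cite{WSK} predicted the collapse for constant gains. They considered the compound channel, in which one code must work for all $g_k$ in a given set, and they let the size of the set grow. For generic finite sets this turned out to be false. When $M=K=2$, there are $\frac43$ degrees of freedom however large the sets are, and $\frac32$ if $g_1$ is known \cite{GJW}, \cite{MA}. These papers give upper bounds for a continuum of constant states as well, and we are not aware of better ones.

Our main result proves Conjecture \ref{conj} for every $T$.

\begin{theorem}
\label{main}
Assume the gains are known to finite precision. Then for $1\le T\le\infty$ and $P\ge3$
$$C_T(P)\le\frac12\log P+(K-1)\log\log P+O(1),$$
where the $O(1)$ term depends only on $D,M,K$.\footnote{For complex channels, identify $\C^n$ with $\R^{2n}$. The same proof gives twice this bound.}
\end{theorem}

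Taking $T=\infty$ and uniform laws, we get the same bound for any compound channel whose state sets have positive measure. Cooperation between transmitters can only help, so the bound also holds for interference channels. In particular, the $K/2$ degrees of freedom that real interference alignment \cite{MGMK} achieves for almost all constant gains do not survive any fixed uncertainty.

The double logarithm is not an artifact. Consider the compound channel
\begin{equation}
\label{can}
Y_1=x_1+Z_1,\qquad Y_2=x_2+tx_1+Z_2,
\end{equation}
where the constant $t\in[a,b]$ is known only to the receiver. Let $C_{[a,b]}(P)$ be its sum capacity, with the error probabilities required to tend to zero uniformly in $t$.

\begin{theorem}
\label{exact}
For $0\le a<b\le1$ we have, as $P\to\infty$,
$$C_{[a,b]}(P)=\frac12\log P+\log\log P-\log\log\frac{1+b}{1+a}+o(1).$$
\end{theorem}

Both upper bounds come from the next inequality, which assumes nothing about the dependence between $X$ and $V$. We write $h$ for differential entropy. Unless stated otherwise, $C$ denotes an absolute constant.

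\begin{theorem}
\label{ent}
Let $P\ge3$, and let $X,V$ be random vectors in $\R^n$ with $\Ex(|X|^2+|V|^2)\le nP$. Let $U$ be any random vector, and let $Z$ be a standard Gaussian independent of $(X,V,U)$. Then
$$\int_{-1/2}^{1/2}\exp\Big(\frac{h(V+Z|U)-h(X+tV+Z|U)}{n}\Big)dt\le\log P+C\log\log P.$$
\end{theorem}

Think of $t\mapsto(X+tV,t)$ as a random line in $\R^{n+1}$. The theorem says that lines with many directions cannot have small cross sections at many heights, so it is a Kakeya estimate. The Kakeya conjecture was proved in $\R^3$ by Wang and Zahl \cite{WZ}. In all dimensions it follows from the recent proof of the local smoothing conjecture by OpenAI \cite{OAI}, see also \cite{Wa}. However, the conjecture concerns a fixed dimension, and a capacity bound requires letting $n\to\infty$ with $P$ fixed.

The idea of using the quaternionic Monge--Amp\`ere equation for problems of this kind is due to \cite{OAI}. See \cite{HJ} for other recent uses of Monge--Amp\`ere equations in this area. We do not use any estimate from these papers. Our only substantial external input is Alesker's solution of the Dirichlet problem in a ball.

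Section \ref{s2} sets up an energy, and Section \ref{s3} uses it to prove a volume estimate. Theorems \ref{ent} and \ref{main} are deduced in Section \ref{s4}. Section \ref{s5} contains the matching construction.

\section{A superharmonic energy}
\label{s2}

Identify $\HH^d$ with $\R^{4d}$. For $e\in\{1,\ii,\jj,\kk\}$, let $J_e$ be the real matrix of right multiplication by $e$. It is orthogonal, and antisymmetric if $e\ne1$. For a smooth real function $u$, put
$$\He u=\sum_eJ_e^T(D^2u)J_e.$$
This symmetric matrix commutes with each $J_e$, and $\langle\He u(q)\xi,\xi\rangle$ is the Laplacian of $t\mapsto u(q+\xi t)$ at $0\in\HH$. When $\He u>0$, define
$$\MA(u)=(\det\He u)^{1/4}.$$
This is the Moore determinant of the quaternionic Hessian \cite{Al1}. It is homogeneous of degree $d$, and it increases with $\He u$. By Minkowski's determinant inequality, it is superadditive.

\begin{theorem}[Alesker \cite{Al2}, see also \cite{Zh}]
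Let $\Omega\subset\HH^d$ be an open ball and let $f\in C^\infty(\overline\Omega)$ be strictly positive. There is a unique $u_f\in C^\infty(\overline\Omega)$ with $\He u_f>0$, $\MA(u_f)=f$ and $u_f=0$ on $\partial\Omega$.
\end{theorem}

Since $u_f$ is subharmonic, it is nonpositive. Define the energy
$$\E(f)=\int_\Omega(-u_f)f\ \ge0.$$

The linearization of $\MA$ at $u$ is $Lw=\tr(\Gamma D^2w)$, where $\Gamma=\MA(u)H^{-1}$ and $H=\He u$. The columns of $\Gamma$ are divergence free, as in \cite{Al1}. To check this, write
$$\sum_i\partial_i\Gamma_{ij}=\MA(u)\sum_k\Big[\tr(H^{-1}D^2\partial_ku)-\sum_{i,l}(H^{-1})_{il}\partial_iH_{lk}\Big](H^{-1})_{kj}.$$
The second term in the bracket equals
$$\sum_e\sum_{i,m,p}(H^{-1}J_e^T)_{im}\,\partial_i\partial_m\partial_pu\,(J_e)_{pk}.$$
For $e\ne1$ the matrix $H^{-1}J_e^T$ is antisymmetric, so it contributes nothing. The contribution of $e=1$ cancels the first term. Thus $Lw=\operatorname{div}(\Gamma\nabla w)$.

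If $\He u,\He w>0$, averaging $\Gamma$ along the segment from $u$ to $w$ gives
$$\MA(w)-\MA(u)=\operatorname{div}(\overline\Gamma\,\nabla(w-u)),\qquad\overline\Gamma>0.$$
This yields the two comparison principles familiar from \cite{BT}. First, by the maximum principle,
\begin{equation}
\label{c1}
\MA(w)\ge f\text{ in }\Omega,\quad w\le0\text{ on }\partial\Omega\quad\Longrightarrow\quad w\le u_f.
\end{equation}
Second, if $w\ge u$ on the boundary of a bounded open set, then inside that set
\begin{equation}
\label{c2}
\int_{\{w<u\}}\MA(u)\le\int_{\{w<u\}}\MA(w).
\end{equation}
For this, apply the divergence theorem on $\{w+c<u\}$ and let $c\downarrow0$ through regular values.
\medskip

Let $\phi_\epsilon$ be a smooth probability density supported in the ball of radius $\epsilon$ about the origin. For a bounded random vector $A$ in $\HH^d$, write
$$\E_\epsilon[A]=\E(f),\qquad f(q)=\epsilon+\Ex\,\phi_\epsilon(q-A).$$
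The next computation is the quaternionic version of the second variation of the Monge--Amp\`ere energy in K\"ahler geometry.

\begin{proposition}
\label{super}
Let $A,B$ be bounded random vectors in $\HH^d$. The function $t\mapsto\E_\epsilon[A+Bt]$ is smooth and superharmonic on the set of $t\in\HH$ for which the closed $\epsilon$-neighborhood of the support of $A+Bt$ lies in $\Omega$.
\end{proposition}
\begin{proof}
Let $f$ and $u=u_f$ correspond to $A+Bt$. By the Schauder estimates and the implicit function theorem, $u$ depends smoothly on $t$. Use a subscript $e$ for the derivative in $t$ in the direction $e$. Then $Lu_e=f_e$, and $u_e=0$ on $\partial\Omega$. Homogeneity gives $Lu=d\,f$, so $\int u_ef=\frac1d\int uf_e$. Hence $\E_e=(1+\frac1d)\int(-u)f_e$, and
$$\frac d{d+1}\Delta_t\E=-\sum_e\int uf_{ee}+Q,\qquad Q:=-\sum_e\int u_ef_e.$$
Let $\nu$ be the measure $\phi_\epsilon(q-A-Bt)\,dq\,d\mathbb P$, and put $\zeta=\sum_eJ_e^T\nabla u_e$. Integrating by parts we find
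$$\sum_e\int uf_{ee}=\int\langle HB,B\rangle\,d\nu,\qquad Q=-\int\langle\zeta,B\rangle\,d\nu.$$
Using $f_e=Lu_e$ instead, we find
\begin{equation}
\label{boch}
Q=\sum_e\int\langle\Gamma\nabla u_e,\nabla u_e\rangle=\int\langle\Gamma\zeta,\zeta\rangle.
\end{equation}
To justify the last equality, note that for $e\ne e'$ the matrix $J_{e'}\Gamma J_e^T=\Gamma J_{e'}J_e^T$ is antisymmetric and divergence free. Each cross term therefore integrates to zero.

The marginal of $\nu$ in $q$ is at most $f\,dq$, and $fH^{-1}=\Gamma$. By Cauchy--Schwarz and \eqref{boch},
$$Q^2\le\int\langle H^{-1}\zeta,\zeta\rangle\,d\nu\int\langle HB,B\rangle\,d\nu\le Q\int\langle HB,B\rangle\,d\nu.$$
It follows that $\Delta_t\E\le0$.
\end{proof}

We next look at densities concentrated near a subspace. For a real two dimensional subspace $\Pi\subset\HH$, write $q=x+y$ with $x\in\Pi^d$ and $y\in(\Pi^\perp)^d$. If $w=g(|y|^2)$, then the eigenvalues of $\He w$ are
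\begin{equation}
\label{eig}
4g'\ \text{ ($4d-4$ times)},\qquad4(g'+|y|^2g'')\ \text{ ($4$ times)}.
\end{equation}
Indeed, left and right multiplication by unit quaternions preserve these eigenvalues, and together they generate $SO(4)$. So we may take $\Pi^\perp=\C$. Then for $\xi=\xi_1+\xi_2\jj$ with $\xi_1,\xi_2\in\C^d$,
$$\langle\He w\,\xi,\xi\rangle=\sum_{l=1}^2\big(4g'|\xi_l|^2+4g''|\langle y,\xi_l\rangle_\C|^2\big).$$
Integrating in polar coordinates, \eqref{eig} gives
\begin{equation}
\label{mass}
\int_{|y|^2\le s}\MA(w)\,dy=\gamma\,(2sg'(s))^d,\qquad\gamma:=\frac{(2\pi)^d}{d!}.
\end{equation}

\begin{lemma}
\label{low}
Let $\K\subset\Pi^d\cap\Omega$ be compact, with $2d$ dimensional measure $|\K|>0$. Let $0<\eta<\frac14$ and $C_0>0$, and put
$$m=\Big(\frac{\eta}{3\gamma|\K|}\Big)^{1/d}.$$
The following holds for all small enough $\epsilon$. If the integral of $f$ over the $C_0\epsilon$-neighborhood of $\K$ is at least $1-\eta$, then $\E(f)\ge(1-3\eta)m\log\frac1\epsilon$.
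\end{lemma}
\begin{proof}
Choose a neighborhood $O\Subset\Omega$ of $\K$ in $\Pi^d$ with $|O|\le2|\K|$. Choose a smooth $\chi:\Pi^d\to[0,1]$ that vanishes near $\K$ and equals $1$ outside $O$. Fix $C_1$ so that the operator norm of $\He\chi$ is at most $4C_1$. With $\ell=\log\frac1\epsilon$, consider on $O\times\{|y|<1/\ell\}$ the function
$$w=m\Big[\frac12\log\big(\ell^2(|y|^2+\epsilon^2)\big)+\ell\big(\chi(x)+C_1|y|^2\big)\Big].$$
On the boundary of this set we have $w\ge0\ge u_f$. Since $\He|y|^2=4I$,
$$0<\He w\le m\,\He\Big[\frac12\log(|y|^2+\epsilon^2)+2\ell C_1|y|^2\Big].$$
So \eqref{c2} and \eqref{mass} give, for small $\epsilon$,
$$\int_{\{w<u_f\}}f\le2|\K|\gamma m^d\Big(1+\frac{4C_1}\ell\Big)^d\le\eta.$$
The rest of the $C_0\epsilon$-neighborhood of $\K$ carries mass at least $1-2\eta$. On it, $-u_f\ge-w\ge m(\ell-\log\ell-O(1))$.
\end{proof}

The proof shows that the threshold for $\epsilon$ is uniform when $\K\subset\frac12\Omega$ ranges over the images of a fixed set under a compact family of injective linear maps.

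\section{A Kakeya estimate in high dimensions}
\label{s3}

\begin{theorem}
\label{vol}
Let $\eta>0$ be smaller than a suitable absolute constant, let $d\ge d_0(\eta)$ and $0<\delta\le r$. Let $X,V$ be random vectors in $\R^d$ with $|X|,|V|\le r$, and assume $V$ has density at most $\rho$.

Consider finitely many nonoverlapping intervals $I_l\subset[-1,1]$ and compact sets $E_l\subset\R^d$. Assume that for each $l$, with probability at least $1-\eta$,
$$\overline B(X+\lambda V,\delta)\subset E_l\quad\text{for all }\lambda\in I_l.$$
Then
$$\sum_l|I_l|\,(\rho|E_l|)^{-1/d}\le(2+C\eta)\Big(\log\frac r\delta+C\log\frac1\eta\Big).$$
\end{theorem}
\begin{proof}
We may assume that the $I_l$ are closed and disjoint, and that $E_l\subset\overline B(0,3r)$. Let $\Omega$ be the ball of radius $R=20r\eta^{-3}$ about the origin in $\HH^d$. All random vectors below take values in $\frac12\Omega$. We fix all the data and let $\epsilon\to0$ at the end.

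We start with a configuration that does not involve $X$, and bound its energy directly. We then use Proposition \ref{super} three times.
\medskip

{\em The initial configuration.} Let $G$ be uniform in the ball $B\subset\R^d$ of radius $r\eta^{-3}$ about the origin. Split $q=x+y$ with respect to $\Pi_0=\operatorname{span}(\ii,\kk)$, and put $\sigma^2=\eta^5\delta^2/d$. By \eqref{mass},
$$p(y)=\gamma^{-1}\MA\Big(\frac12\log(|y|^2+\sigma^2)\Big)$$
is a probability density on $(\Pi_0^\perp)^d$ that gives $\{|y|^2\le s\}$ the mass $(\frac s{s+\sigma^2})^d$. Thus $|y|\le\eta^2\delta$ with probability at least $1-\eta$, and $\frac{\sigma^2}{|y|^2+\sigma^2}$ has mean $\frac1{d+1}$. Let $N$ have density $p$, conditioned on $|N|\le\eta^2\delta$. Then
\begin{equation}
\label{mean}
\Ex\frac1{|N|^2+\sigma^2}\le\frac2{\eta^5\delta^2}.
\end{equation}
Take $G$, $N$ and $(X,V)$ independent, and set
$$A_0=\eta^{-1}V\ii+G\kk+N,\qquad m_0=\eta\Big(\frac{2\rho}{\gamma|B|}\Big)^{1/d}.$$
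Since $\log p$ is Lipschitz, for small $\epsilon$ the density $f$ associated with $A_0$ satisfies $f\le\epsilon+m_0^d\gamma p(y)$. Superadditivity and \eqref{c1} give
$$u_f\ge\frac{m_0}2\log\frac{|y|^2+\sigma^2}{2R^2}+\frac{\epsilon^{1/d}}8(|q|^2-R^2).$$
Integrate against $f$, and use \eqref{mean} and Jensen's inequality. For small $\epsilon$ we get
\begin{equation}
\label{up}
\E_\epsilon[A_0]\le m_0\Big(\log\frac r\delta+C\log\frac1\eta\Big).
\end{equation}

{\em Inserting $X$.} The function $s\mapsto\E_\epsilon[A_0+Xs]$ is nonnegative and superharmonic. The points of the unit sphere of $\HH$ within $\sqrt\eta$ of $\Pi_0$ form a proportion $\eta$ of the sphere. By the mean value inequality, there is a unit $s$ outside this set such that
\begin{equation}
\label{m1}
\E_\epsilon[A_0+Xs]\le(1-\eta)^{-1}\E_\epsilon[A_0].
\end{equation}
Choose an orthonormal basis $\alpha,\beta$ of $\Pi_0^\perp$ so that
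$$s=s'+s_3\kk,\qquad s'=s_0\alpha+s_1\ii,\qquad s_0\ge\sqrt\eta.$$
Write $N=N_1\alpha+N_2\beta$ with $N_1,N_2\in\R^d$.
\medskip

{\em Removing the component along $\beta$.} Consider
$$F(c)=\E_\epsilon[\eta^{-1}V\ii+G\kk+Xs+N_1\alpha+N_2c]$$
on the half ball $|c|\le\eta^{-1}$, $z:=\langle c,\beta\rangle\ge0$. The function
$$1-\eta^2|c|^2+4\eta^2z^2-4\eta z$$
is harmonic. It is at most $1$ on the flat part of the boundary, at most $0$ on the curved part, and at least $1-4\eta$ at $\beta$. By the minimum principle, there is $c=c_0\alpha+c_1\ii+c_3\kk$ with $|c|\le\eta^{-1}$ and
\begin{equation}
\label{m2}
F(c)\le(1-4\eta)^{-1}F(\beta)=(1-4\eta)^{-1}\E_\epsilon[A_0+Xs].
\end{equation}
The random vector in $F(c)$ equals $X's'+\eta^{-1}V'\ii+G'\kk$, where
$$X'=X+\frac{N_1+c_0N_2}{s_0},\qquad V'=V+\eta\big(c_1N_2-s_1(X'-X)\big),$$
$$G'=G+s_3X+c_3N_2.$$
Since $|N|\le\eta^2\delta$, we have $|X'-X|+|V'-V|\le\delta$.
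\medskip

{\em Comparing with the cross sections.} Let
$$\Phi(t)=\E_\epsilon[X's'+G'\kk+V't],\qquad|t|\le\eta^{-3},$$
so that $\Phi(\eta^{-1}\ii)=F(c)$. In the plane $\Pi=\operatorname{span}(s',\kk)$, consider the disjoint rectangles
$$S_l=\{\lambda s'+\tau\kk:\ \lambda\in I_l,\ |\tau|\le\eta^{-2}\}.$$
For $t\in S_l$, the random vector in $\Phi(t)$ is $(X'+\lambda V')s'+(G'+\tau V')\kk$. With probability at least $1-\eta$, it lies in
$$\K_l=E_ls'+(1+4\eta)\overline B\kk,\qquad|\K_l|=|s'|^d(1+4\eta)^d|E_l||B|.$$
Put $m_l=(\frac\eta{3\gamma|\K_l|})^{1/d}$. Lemma \ref{low} with $C_0=2r+1$ shows that
\begin{equation}
\label{near}
\Phi(t)\ge(1-3\eta)m_l\log\frac1\epsilon\qquad\text{if }\operatorname{dist}(t,S_l)\le\epsilon.
\end{equation}
Although $s$ and $c$ depend on $\epsilon$, the uniformity noted after the lemma applies because $\sqrt\eta\le|s'|\le1$.

The function
$$\Psi(t)=\frac1{2\pi}\sum_lm_l\int_{S_l}\frac{d\omega}{|t-\omega|^2},$$
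where $d\omega$ is area, is harmonic off the rectangles. Suppose $\operatorname{dist}(t,S_l)=\epsilon$, and let $\omega_0$ be the nearest point of $S_l$. Convexity gives $|t-\omega|^2\ge\epsilon^2+|\omega-\omega_0|^2$ on $S_l$. Hence $\Psi(t)\le m_l\log\frac1\epsilon+O(1)$, with the last term bounded independently of $\epsilon$. By \eqref{near}, $\Phi\ge(1-4\eta)\Psi$ at all such points once $\epsilon$ is small.

Let $\Sigma=\sum_lm_l|s'||I_l|$. On the sphere $|t|=\eta^{-3}$ we have $\Phi\ge0$ and $\Psi\le C\eta^4\Sigma$. Also
$$\Psi(\eta^{-1}\ii)\ge\frac\Sigma{2\pi}\int_{-\eta^{-2}}^{\eta^{-2}}\frac{d\tau}{(\eta^{-1}+1)^2+\tau^2}\ge(1-C\eta)\frac{\eta\Sigma}2.$$
Apply the minimum principle to $\Phi-(1-4\eta)\Psi$ on the ball with the $\epsilon$-neighborhoods of the rectangles removed. It gives
\begin{equation}
\label{m3}
F(c)=\Phi(\eta^{-1}\ii)\ge(1-C\eta)\frac{\eta\Sigma}2.
\end{equation}
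Finally,
$$\frac{\eta\Sigma}{m_0}=\frac{(\eta/6)^{1/d}}{1+4\eta}\sum_l|I_l|\,(\rho|E_l|)^{-1/d},$$
and $(\eta/6)^{1/d}\ge1-\eta$ for $d\ge d_0(\eta)$. The theorem follows from \eqref{up}, \eqref{m1}, \eqref{m2} and \eqref{m3}.
\end{proof}

\section{The proof of Theorems \ref{ent} and \ref{main}}
\label{s4}

We begin with Theorem \ref{ent}. It suffices to treat constant $U$. Indeed, we may then apply the result conditionally on $U$, with $3+\frac1n\Ex(|X|^2+|V|^2\,|\,U)$ in place of $P$. Averaging gives the general case, since the exponential is convex and the right hand side is concave in $P$. We may also assume that $P$ is large.

Put $\eta=1/\log P$. Cut $[-\frac12,\frac12]$ into finitely many intervals $I_l$ of length at most $\eta^{3/2}/(2\sqrt P)$, and pick arbitrary $t_l\in I_l$. Let $Z'$ be another independent standard Gaussian. Form $(\mathbf X,\mathbf V)$ by concatenating $m$ independent copies of $(X+\frac12Z',V+Z)$. We will apply Theorem \ref{vol} with
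$$d=mn,\qquad r=2\sqrt{dP},\qquad\delta=\eta^{3/2}\sqrt d,$$
and with $m$ large.

Let $p_l$ be the density of $\mathbf Y_l=\mathbf X+t_l\mathbf V$, and let $h_l=h(X+t_lV+Z)$. The Gaussian part of $\mathbf Y_l$ has variance $\frac14+t_l^2\in[\frac14,1]$ in each coordinate. Therefore
$$h(\mathbf Y_l)\le mh_l,\qquad D^2\log p_l\ge-4I,\qquad\Ex|\nabla\log p_l(\mathbf Y_l)|^2\le4d.$$
By the law of large numbers and Markov's inequality, with probability at least $1-\frac\eta2$ we have
$$\log p_l(\mathbf Y_l)\ge-mh_l-\eta d,\qquad|\nabla\log p_l(\mathbf Y_l)|\le4\sqrt{d/\eta}.$$
On this event, Taylor's formula shows that $\overline B(\mathbf Y_l,2\delta)$ is contained in the compact set
$$E_l=\{\log p_l\ge-mh_l-17\eta d\},\qquad|E_l|\le e^{mh_l+17\eta d}.$$

Now condition on the event that $|\mathbf X|,|\mathbf V|\le r$, and that the density of $\mathbf V$, evaluated at $\mathbf V$, is at most $e^{-mh(V+Z)+\eta d}$. Its probability tends to $1$ as $m\to\infty$. Since $|I_l|r\le\delta$, the hypotheses of Theorem \ref{vol} hold with $\rho=2e^{-mh(V+Z)+\eta d}$. We conclude that
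\begin{align*}
\sum_l|I_l|\exp\Big(\frac{h(V+Z)-h_l}n\Big)&\le(2+C\eta)\Big(\frac12\log P+C\log\frac1\eta\Big)\\
&\le\log P+C\log\log P.
\end{align*}
The points $t_l$ were arbitrary, so this proves Theorem \ref{ent}.
\bigskip

We turn to Theorem \ref{main}. In the rest of this section, constants may depend on $D,M,K$.

Consider first one block, of length $n'$, on which $\sum_m\Ex|x_m|^2=n'P'$. Let $g\sim\mu_k$ and $g'\sim\mu_{k-1}$, where $k\ge2$. Let $U$ be such that $(x,U)$, $g$, $g'$ and $Z$ are independent. We claim that
\begin{equation}
\label{block}
h(g'\cdot x+Z|U,g')-h(g\cdot x+Z|U,g)\le n'\big(\log\log(P'+3)+C\big).
\end{equation}
Fix the value of $g'$, and for $\xi\in\R^M$ put
$$\Theta(\xi)=\exp\Big(\frac{h(g'\cdot x+Z|U)-h(\xi\cdot x+Z|U)}{n'}\Big).$$
Theorem \ref{ent} with $X=\xi\cdot x$ and $V=g'\cdot x$ gives
$$\int_{|\xi|\le D}\Theta(\xi)\,d\xi\le\int_{|\xi|\le2D}\int_{-1/2}^{1/2}\Theta(\xi+tg')\,dt\,d\xi\le C\log(P'+3).$$
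As $g$ has bounded density, $\Ex\log\Theta(g)\le\log\Ex\Theta(g)\le\log\log(P'+3)+C$. Averaging over $g'$ proves \eqref{block}.

Now take a whole code. From here on, entropies are also conditioned on the gains. They depend only on the marginal channels, so we may take the gains and noises of different receivers to be independent. Write $W_{\ge k}=(W_k,\ldots,W_K)$.

Change $Y_{k-1}$ into $Y_k$ one block at a time. By the chain rule, each step lowers the entropy given $W_{\ge k}$ by the left hand side of \eqref{block}. Here $U$ consists of $W_{\ge k}$ together with the current outputs and the gains on the other blocks. Summing over the blocks and using concavity, we get
\begin{equation}
\label{all}
h(Y_{k-1}|W_{\ge k})-h(Y_k|W_{\ge k})\le n(\log\log P+C).
\end{equation}

For achievable rates, Fano's inequality gives
$$nR_k\le h(Y_k|W_{\ge k+1})-h(Y_k|W_{\ge k})+o(n).$$
Adding these inequalities, we find that $n\sum_kR_k$ is at most
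$$h(Y_K)-h(Z_1)+\sum_{k=2}^K\big[h(Y_{k-1}|W_{\ge k})-h(Y_k|W_{\ge k})\big]+o(n).$$
The first difference is at most $\frac n2\log(1+D^2MP)$. Together with \eqref{all}, this proves Theorem \ref{main}.

\section{The proof of Theorem \ref{exact}}
\label{s5}

Put
$$\Lambda=\int_a^b\frac{dt}{1+t}=\log\frac{1+b}{1+a}.$$
Let $Y_{2,t}$ be the second output in \eqref{can}. Its power is at most $(1+t)^2(P+1)$. As in the previous section, achievable rates satisfy
\begin{align*}
R_1+R_2\le{}&\log\big((1+t)\sqrt{P+1}\big)\\
&+\frac{h(Y_1|W_2)-h(Y_{2,t}|W_2)}n+o_{n\to\infty}(1),
\end{align*}
uniformly in $t\in[a,b]$. Exponentiate, divide by $1+t$ and integrate. Theorem \ref{ent} with $X=x_2+\frac12x_1$, $V=x_1$, $U=W_2$ and $4P$ in place of $P$ gives
$$\Lambda e^{R_1+R_2}\le\sqrt{P+1}\,(\log P+C\log\log P).$$
This is the upper bound.
\medskip

For the lower bound we need families of lines for which Theorem \ref{vol} is nearly an equality. As in the planar construction of \cite{Ke}, different scales of the direction will focus at different heights. The scales come from successive refinement \cite{EC} rather than from binary digits. This makes them orthogonal, which is what produces the sharp constant.

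\begin{proposition}
\label{cons}
Let $S$ be large and $n\ge n_0(S)$. Let $B$ be the unit ball of $\R^n$. There is a Borel map $X:B\to9B$ with the following property. For each $t\in[a,b]$, the $S^{-2}e^{-S}$-neighborhood of $\{X(v)+tv:v\in B\}$ has volume at most
$$\Big((1+o(1))\frac{(1+t)\Lambda}{2S}\Big)^n|B|.$$
Here $o(1)\to0$ as $S\to\infty$, uniformly in $t$ and $n$.
\end{proposition}
\begin{proof}
Let $\tau=1/S$, $\kappa=\Lambda/S$ and $J=\lceil2S/\tau\rceil$. The unit sphere of $\R^m$ can be covered by $e^{m\tau+o(m)}$ caps of angular radius $\arcsin e^{-\tau}$, see \cite{Wy}. Through each center draw a great circle, and add to the centers a fine net of this circle, of size depending only on $\tau$. We obtain a set of $e^{m\tau+o(m)}$ unit vectors such that each unit vector $\xi$ satisfies
\begin{equation}
\label{net}
1-e^{-2\tau}\le\langle\xi,e\rangle^2\le2\tau
\end{equation}
for some $e$ in the set.

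Given $v\in B$, put $r_0=v$. For $1\le l\le J$, fix such a set in the orthogonal complement of $e_1,\ldots,e_{l-1}$. Let $e_l$ be its first element that satisfies \eqref{net} for the direction of $r_{l-1}$, or simply its first element if $r_{l-1}=0$. Put
$$v_l=\langle r_{l-1},e_l\rangle e_l,\qquad r_l=r_{l-1}-v_l.$$
Then $v=v_1+\ldots+v_J+r_J$ is an orthogonal decomposition, and
$$|r_l|\le e^{-l\tau},\qquad|v_l|^2\le2\tau e^{-2(l-1)\tau}.$$
Define
$$X(v)=-\sum_{l=1}^Jt_lv_l,\qquad1+t_l=(1+a)e^{\kappa(l\tau-\frac12)}.$$
Since $|t_l|\le9$, we have $|X(v)|\le9$.

Fix $t\in[a,b]$. Write $1+t=(1+a)e^{\kappa s}$ with $0\le s\le S$, and let $j=\lfloor s/\tau\rfloor$. We split
$$X(v)+tv=\sum_{l\le j}(t-t_l)v_l+\sum_{l>j}(t-t_l)v_l+tr_J.$$
The first sum is bounded and lies in one of $e^{nj\tau+o(n)}$ subspaces of dimension $j$. Its possible values are thus covered by $e^{nj\tau+o(n)}$ balls of radius $S^{-2}e^{-S}$. The last term has norm at most $e^{-2S}$.

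For the middle sum, note that $t-t_l=(1+t)(1-e^{\kappa(l\tau-s-\frac12)})$. By orthogonality and comparison with an integral, its squared norm is at most
$$(1+t)^2\kappa^2e^{-2j\tau}\Big(\int_0^\infty\big(\xi-\tfrac12\big)^2\,2e^{-2\xi}\,d\xi+o(1)\Big).$$
The integral equals $\frac14$. Both $S^{-2}e^{-S}$ and $e^{-2S}$ are $o(\kappa e^{-j\tau})$. So the neighborhood in question is covered by $e^{nj\tau+o(n)}$ balls of radius $(1+o(1))(1+t)\frac\kappa2e^{-j\tau}$, and the volume bound follows.
\end{proof}

It remains to build the code. The first message is sent by binning, as in \cite{Ma}. The map $X$ compresses the interference that this causes at the second receiver. Put
$$Q=\frac P{(\log P)^2},\qquad S=\frac12\log Q-3\log\log P,\qquad\theta=\frac1{\log P}.$$
From now on $o(1)$ refers to $P\to\infty$. Note that $2S=(1+o(1))\log P$ and $S^{-2}e^{-S}\sqrt Q\ge6$.

Rescale the map $X$ to the ball of radius $\sqrt{nQ}$, and let
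$$A_t=\{X(v)+tv:\ |v|\le\sqrt{nQ}\}.$$
By Proposition \ref{cons}, the $6\sqrt n$-neighborhood of $A_t$ has volume at most
\begin{equation}
\label{At}
\Big((1+o(1))\frac{(1+t)\Lambda\sqrt{nQ}}{\log P}\Big)^n|B|.
\end{equation}

All codewords are chosen independently. For each value $w$ of $W_2$, pick $u(w)$ uniformly in the ball of radius $\sqrt n(\sqrt P-9\sqrt Q)$. Let $R_1=\frac12\log Q-3\theta$. For each value of $W_1$, pick a bin of $\lceil(e^\theta\sqrt{P/Q})^n\rceil$ points uniformly in the ball of radius $\sqrt{nP}$.

The encoder takes $u=u(W_2)$, and lets $x_1$ be the first point of the bin of $W_1$ within $\sqrt{nQ}$ of $u$. Each point qualifies with probability $(Q/P)^{n/2}$, so one exists with probability tending to $1$ as $n\to\infty$. If there is none, the encoder sends zero. Otherwise it sends $x_1$ and
$$x_2=u+X(v),\qquad v=x_1-u.$$
Both vectors have norm at most $\sqrt{nP}$.

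The first receiver looks for the bin that has a point within $(1+\theta)\sqrt n$ of $Y_1$. The correct bin passes this test with probability tending to $1$. The other bins are independent of $Y_1$, so the probability that one of them passes is $O\big((e^{-2\theta}(1+\theta))^n\big)$. This tends to zero.

The second receiver rounds its gain to the nearest point $t$ of a fixed finite $\frac1P$-net of $[a,b]$. If $|Z_2|\le2\sqrt n$, its output is within $3\sqrt n$ of
$$x_2+tx_1=(1+t)u+X(v)+tv.$$
It looks for the unique $w$ such that $Y_2-(1+t)u(w)$ is within $3\sqrt n$ of $A_t$. The correct message has this property. If a wrong $w$ has it, then $x_2+tx_1-(1+t)u(w)$ is within $6\sqrt n$ of $A_t$. Since $u(w)$ is independent of $(x_1,x_2)$, \eqref{At} bounds the probability that this happens for some wrong $w$ by
$$e^{nR_2}\Big((1+o(1))\frac{\Lambda\sqrt{Q/P}}{\log P}\Big)^n.$$
This tends to zero as $n\to\infty$ for a suitable
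$$R_2=\frac12\log\frac PQ+\log\log P-\log\Lambda-o(1).$$
The net does not depend on $n$. A union bound over the net therefore shows that some choice of codewords has small error probability for all gains at once. Adding $R_1$ and $R_2$ completes the proof of Theorem \ref{exact}.

\end{document}
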